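# An infinite finitely presented group with two conjugacy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite finitely presented group in which all nontrivial elements are conjugate. Every finitely generated torsion-free group with solvable power problem embeds in such a group. In particular, a finitely presented group of exponential growth can have bounded conjugacy growth.

## 1. Introduction

Antolín and Sale [AS, §2.2] apply their permutation conjugacy length function to the conjecture, which they attribute to Guba and Sapir [GS], that finitely presented groups of exponential growth have exponential conjugacy growth. They prove it when that function is sublinear. Behind the conjecture lies an older question: can an infinite finitely presented group have finitely many conjugacy classes?

**Previous results.** Higman, Neumann and Neumann [HNN] constructed infinitely generated groups with two conjugacy classes. Ivanov constructed infinite finitely generated groups with finitely many classes [Ol, Theorem 41.2]. Osin [Os] embedded every countable torsion-free group in a finitely generated group with two classes, and Hull and Osin [HO] determined the possible conjugacy growth functions of finitely generated groups. These constructions use infinitely many relations.

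Recent preprints prove the Boone–Higman conjecture and construct an infinite finitely presented periodic group [OAI]. Those statements do not bound the number of conjugacy classes, and we do not use them. To my knowledge, no finitely presented group of exponential growth was known to have even subexponential conjugacy growth.

The *power problem* asks, given $g$ and $h$, whether $h\in\langle g\rangle$. It includes the word problem.

**Theorem A.** *There is an infinite finitely presented group with exactly two conjugacy classes. More precisely, every finitely generated torsion-free group $A$ with solvable power problem embeds in a finitely presented torsion-free group with solvable power problem and exactly two conjugacy classes.*

Solvability of the word problem in $A$ would not suffice. A finitely presented group with two classes has solvable conjugacy problem, and Darbinyan [Da] found torsion-free groups with solvable word problem that embed in no finitely generated group with solvable conjugacy problem.

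**Corollary B.**

1. *There is a finitely presented group of exponential growth with bounded conjugacy growth. So the conjecture above is false.*
2. *There is a nontrivial finitely presented group that is divisible, and indeed verbally complete.*
3. *There is a finitely presented group, not virtually cyclic, whose nontrivial virtually cyclic subgroups are all conjugate.*
4. *There is a finitely axiomatizable strongly minimal complete theory.*

Finitely generated examples for (2) are due to Guba [Gu] and Mikhajlovskii–Olshanskii [MO]. Part (3) disproves the conjecture of von Puttkamer and Wu [PW] that finitely presented groups with property BVC are virtually cyclic. Part (4) settles an old question in model theory (see [BB]); its reduction to Theorem A is due to Makowsky [Ma].

**Method.** As in [Os], we start with a countable group $K$ with two classes. We alternately conjugate an element into $K$ and make a generator redundant. Two further ingredients give a finite presentation.

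The first is a self-replicating family of relations with coefficients in a group $L$. Finitely many of them, together with the relations of $L$, imply any prescribed computable list of relations. Higman's theorem then replaces the relations of $L$ by those of a finitely presented subgroup of $K$.

This is circular, since $L$ depends on the relations we choose and these depend on $K$. The second ingredient resolves the circularity. A program that knows its own code chooses the relations, and it acts only after finding a formal proof that the resulting presentation would be hyperbolic *if it never acted again*. This uses Kleene's recursion theorem and a version of Rosser's trick.

## 2. Self-replicating relations

Put $k=5000$ and $n=2k+1$, and fix an alphabet $Y=\{y_1,\dots,y_r\}$. In a *labelled graph*, each oriented edge $e$ carries a letter $y(e)\in Y^{\pm1}$, with $y(\bar e)=y(e)^{-1}$. A *tile* is a based oriented cycle of length $n$. Its *shape* is the word it spells, which need not be reduced.

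**Lemma 1.** *One can compute a finite labelled graph $\Lambda$ of girth $n$ and a family of tiles in it with two properties. No two of the tiles share a path of length $2$. For each of the $(2r)^n$ shapes, the number of tiles of that shape exceeds the number of edges of $\Lambda$.*

*Proof.* Take a prime $q>n(2r)^n$. Consider the group with generators $x_{i,\alpha}$, for $0\le i<n$ and $\alpha\in\mathbb F_q$, and the $q^2$ relators $\prod_{i=0}^{n-1}x_{i,\alpha+i\beta}$. Distinct relators share at most one letter. So the presentation is $C'(1/6)$, the Cayley graph has girth $n$ [LS, V.4.5], and the group is residually finite [Wi, Ag].

Choose a finite quotient $Q$ in which the ball of radius $n$ injects. Its Cayley graph has girth $n$, has $nq|Q|$ edges, and has $q^2|Q|$ relator cycles, no two of which share a path of length $2$. Let $\Lambda$ be the disjoint union of all labellings of this graph. All shapes occur equally often, which gives the inequality. Since such a graph exists, one can be found by search. ∎

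### Bags and systems

The *cone* over a graph is obtained by joining a new vertex to every old vertex by a path of length $k$, with all new edges labelled $y_1$. Each old edge determines a tile of the cone, its *sector*. We use four kinds of graphs, called *bags*.

- A **seed** is a single tile, called an *output*.
- A **replicator** is the cone over $\Lambda$. Its sectors are *inputs*, and the tiles from Lemma 1 are outputs.
- An **$R$-wheel** is the cone over a cycle spelling a word $R$ of length at least $n$. Its sectors are inputs.
- An **arc** is the cone over one edge, whose label will be supplied later. Its one tile is neither an input nor an output.

Wheels and arcs are *special*, and the base of a special bag is its *rim*. Every bag has girth $n$. From now on, "tile" means one of these distinguished tiles.

A *system* $S$ is a set of bags with a set of *matches*. A match pairs an input with an output of the same shape in another bag, and each tile is in at most one match. Let $\mathcal G(S)$ be the graph whose vertices are the bags and whose edges are the matches.

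The group $L(S)$ has the following generators:

- $p(e)$ for each oriented edge $e$ of each bag, except that two rim edges leaving the same vertex share one generator;
- $\ell(\mu,v)$ for each match $\mu$ and each vertex $v$ of its input.

For each of the two edges $e$ of that input leaving $v$, with corresponding output edge $e'$, impose
$$p(e)\,\ell(\mu,v)=p(e').\tag{1}$$
Define the *label* of an edge by
$$\lambda(e)=p(e)^{-1}y(e)\,p(\bar e)\in L(S)*F(Y),$$
and extend $\lambda$ multiplicatively to paths. By (1), matched tiles have conjugate labels. The label of the rim of an $R$-wheel is conjugate to $R$.

### Growing a system

Fix $i_0\ge14$ and a sequence of *instructions* $(\iota_i)_{i\ge i_0}$, each either blank or the name of a special bag. We build a system in phases $i=i_0,i_0+1,\dots$.

Let $\mathcal B_i$ be the set of bags present when phase $i$ begins, and put $\mathcal B_{i_0-1}=\emptyset$. Let $D_i$ be the largest number of tiles in a replicator or in a bag named by some $\iota_j$ with $j\le i$. The *stock* is the minimum, over all shapes, of the number of unmatched outputs of that shape. Put $f(b,D,i)=(b+D)D^{i+2}$.

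Start with $f(0,D_{i_0-1},i_0)$ seeds of each shape. In phase $i$, add replicators, at least one, until the stock is at least $f(|\mathcal B_i|,D_i,i+1)+D_i$. Then add the bag named by $\iota_i$, if any. Whenever a bag is added, match all its inputs by the following rule.

> The bags supplying the outputs are, in the current graph $\mathcal G$, at distance greater than $i$ from one another and from $\mathcal B_{i-1}$.

Suppose all bags involved have at most $D$ tiles. A ball of radius $i$ then contains fewer than $D^{i+2}$ outputs, so a greedy choice obeys the rule whenever the stock is at least $f(|\mathcal B_{i-1}|,D,i)$. Each replicator increases the stock, so by induction the construction never fails. We make the greedy choices in a fixed computable way. Phase $i$ depends only on the instructions up to $\iota_i$.

**Lemma 2.** *For the resulting system $S$:*

*(a) Every cycle of length at most $i$ in $\mathcal G(S)$ lies in $\mathcal B_i$. In particular, the girth exceeds $14$.*

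*(b) The ball of radius $i$ about a bag of $\mathcal B_{i-1}$ lies in $\mathcal B_i$.*

*(c) The normal closure of the finitely many seed labels in $L(S)*F(Y)$ contains $R$ for every $R$-wheel of $S$.*

*Proof.* For (a) and (b), apply the rule to the last-created bag of an offending cycle or path.

For (c), use induction on the order of creation. The inputs of a new bag have labels conjugate to those of earlier outputs. Sectors normally generate the fundamental group of a cone. So the labels of all closed paths in a new replicator or wheel lie in the normal closure. ∎

**Lemma 3.** *For this system, $L(S)$ is torsion-free, and every null word of length $j$ bounds a diagram over (1) with at most $42j$ triangles. The power problem is solvable, uniformly in $r$, $i_0$ and an algorithm computing the instructions.*

*Proof.* Call the vertices of seeds and of copies of $\Lambda$ *large*, and all other vertices of bags *small*. Outputs contain only large vertices.

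Metrize the triangle (1) as a hyperbolic triangle. Its angles at the common start of $p(e),p(e')$, at the end of $p(e)$, and at the end of $p(e')$ are
$$(\pi/7,\ \pi/2,\ \pi/3)\ \text{ if $v$ is small},\qquad(2\pi/7,\ \pi/3,\ \pi/3)\ \text{ if $v$ is large}.$$
The second triangle is a double of the first, so the side lengths are consistent.

We check that the link in the presentation complex has no loop shorter than $2\pi$. The initial ends of the generators $p(e)$ span a part of the link that immerses in $\mathcal G(S)$. Its edges have length at least $\pi/7$, so Lemma 2(a) applies.

The rest of the link is a disjoint union over vertices $v$ of bags. The part for $v$ is the subdivision of a graph with one vertex for each generator $p(e)$ at $v$ and one edge for each matched tile through $v$. If $v$ is large, this graph is simple by Lemma 1 and its edges have length $2\pi/3$. If $v$ is small, it has no loops and its edges have length $\pi$.

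So the universal cover is CAT$(-1)$ [BH, II.5], and $L(S)$ is torsion-free. Each triangle has angle deficit at least $\pi/42$, so Gauss–Bonnet gives the area bound.

In such a diagram, every triangle is joined to the boundary by a chain of at most $42j$ edge-adjacent triangles. Hence the diagram involves only bags within distance $42j+1$ of those involved in its boundary. Lemma 2(b) lets us compute this finite set, which solves the word problem.

In a polyhedral complex with finitely many shapes, cellular isometries are semisimple and their translation lengths form a discrete set [Br]. Apply this to the universal cover of the wedge of all our complexes. We get one positive lower bound for the translation lengths of all nontrivial elements. Thus $g^m=h$ with $g\ne1$ forces $|m|\le C|h|$ for an absolute constant $C$. This solves the power problem. ∎

## 3. The coefficient group

Any program $\Pi$ determines a computable instruction sequence: $\iota_i$ is the instruction printed at its $i$-th computation step, and is blank if there is none. Write $S(r,i_0,\Pi)$ for the resulting system and $L(r,i_0,\Pi)$ for its group. Lemma 3 holds uniformly for these groups, whatever $\Pi$ does.

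**Lemma 4.** *There are torsion-free groups $U\le K$ such that:*

- *$U$ is finitely presented and contains the free product $J$ of $A$ and all the groups $L(r,i_0,\Pi)$;*
- *$K$ is a countable computable group with solvable power problem and two conjugacy classes;*
- *each $L(r,i_0,\Pi)$ is computably embedded in $K$, with decidable membership.*

*Proof.* Torsion-freeness and solvability of the power problem pass to direct products. They also pass to amalgams and HNN extensions whose edge groups have decidable membership and computable identifications. Indeed, conjugate so that $g$ is cyclically reduced. Then either $g$ lies in a vertex group, or normal-form length bounds the possible exponent. Vertex groups have decidable membership. Every step below is of these kinds.

Enumerate $J=\{g_0=1,g_1,\dots\}$. Form the HNN extension $J_1$ of $J*F(b,c)$ that conjugates $b^{-j}cb^j$ to $g_jc^{-j}bc^j$ for all $j\geq0$. It is finitely generated [HNN]. Membership in the associated subgroups is decided by projecting to $F(b,c)$.

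Next we use Higman's rope trick [Hi]. By [BORS], a finitely generated group with solvable word problem embeds without distortion in a finitely presented group with recursive Dehn function. Let $W$ be such an overgroup of $J_1$, so that membership in $J_1$ is decidable in $W$. Choose a finite generating set of $W$ containing one of $J_1$, and let $F_1\le F$ be the corresponding free groups.

The fibre product $D\le E=F\times F$ over $W$ is finitely generated and has decidable membership. So $E'=E*_D\bar E$ is finitely presented. The two copies of $F_1\times1$ generate $M=F_1*_N\bar F_1$, where $N=\ker(F_1\to J_1)$. Membership in $M$ is decidable one syllable at a time, because $(x,x')\in(F_1\times1)D$ exactly when $xx'^{-1}$ maps into $J_1$.

Let $\theta:M\to J_1$ be the natural map on $F_1$ and trivial on $\bar F_1$. Put
$$U=\langle E'\times J_1,\ s\mid s(m,1)s^{-1}=(m,\theta(m))\ \ (m\in M)\rangle.$$
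The relations of $J_1$ follow by conjugating the equalities $w=\bar w$, for $w\in N$, by $s$. Hence $U$ is finitely presented.

Finally fix $1\ne a\in U$ and put $K_0=U$. Obtain $K_{j+1}$ from $K_j$ by adjoining, for each $g\neq1$, a stable letter conjugating $g$ to $a$. Let $K=\bigcup_jK_j$. ∎

Fix these $U$, $K$ and $a$, and distinct generators $u_1,\dots,u_{r-1}$ of $U$. This fixes $r$. Take a new letter $t$ and interpret
$$y_1=t,\qquad y_{j+1}=tu_jt.$$
Then $\langle Y\rangle=\langle U,t\rangle$.

## 4. Good presentations and certificates

We consider presentations $P=\langle K',Z\mid\mathcal R\rangle$, where $K'\ge K$, the set $Z$ is finite and contains $t$, and the relators have bounded length. Every element of $K'$ is a letter, and all relations of length at most $3$ in $K'$ are understood to be relators. Length, area and the Cayley graph refer to this presentation.

Call $P$, with group $G$, **good** if:

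- **(G1)** $K'$ embeds in $G$, and $P$ satisfies a linear isoperimetric inequality;
- **(G2)** every element whose powers have bounded length is conjugate into $K'$;
- **(G3)** $K'$ is malnormal in $G$;
- **(G4)** the double cosets $K'zK'$, for $z\in Y^{\pm1}\cup\{1\}$, are pairwise distinct.

For example, $K*\langle t\rangle$ is good. When $K'$ embeds, it makes no difference to (G1) whether cells of $K'$ are counted, since adjacent ones can be merged and retriangulated.

The next lemma is a form of Gromov's local-to-global principle.

**Lemma 5.** *There is a computable function $\tau(C,\rho)$ with the following property. Suppose all relators have length at most $\rho$, and $\operatorname{Area}(w)\le C|w|$ whenever $\operatorname{Area}(w)\le\tau(C,\rho)$. Then $\operatorname{Area}(w)\le2C|w|$ for every null word $w$.*

*Proof.* Take a counterexample $w$ of least area $m$ and a minimal diagram for it. The dual graph is planar, with degrees at most $\rho$. By the planar separator theorem [LT], there is a computable $s=s(C,\rho)$ such that deleting at most $m/(4C)$ dual edges leaves components with at most $s$ vertices.

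Fill the holes in each corresponding union of faces, obtaining minimal subdiagrams $\Delta_j$ with
$$|\partial\Delta_j|\le\rho s,\qquad\sum_j|\partial\Delta_j|\le|w|+m/(2C).$$
Removing a boundary face from $\Delta_j$ leaves a minimal diagram of area less than $m$. So $\operatorname{Area}(\Delta_j)\le\tau:=1+2C\rho(s+1)$. The hypothesis now gives $m\le C|w|+m/2$, a contradiction. ∎

Under the conclusion of Lemma 5, the Cayley graph is hyperbolic with a computable constant [BH, III.H.2.9]. Hence there is a computable $b=b(C,\rho)$ with two standard properties.

- An isometry moving the ends of a geodesic by at most $1$ moves all its points by at most $b$.
- If $g$ is not loxodromic, then for every $M$ some vertex is moved by at most $b$ by each of $g,\dots,g^M$. For elliptic $g$, use a quasi-centre of an orbit. For parabolic $g$, go far towards its fixed point.

For positive integers $C$ and $M$, the **certificate** $\mathrm{Cert}(C,M)$ consists of the following assertions.

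1. The hypothesis of Lemma 5 holds.
2. $K'$ embeds, and (G4) holds.
3. If $g,\dots,g^M$ have length at most $b$, then an element of length at most $M$ conjugates $g$ into $K'$.
4. If $|x|\le2M+2$ and $x^{-1}K'x\cap K'\ne1$, then $x\in K'$.

Call $P$ *certified* if it satisfies some certificate.

Suppose $K'$ is a sort of a first-order structure $\mathfrak M$, and fixed formulas define the relators of a presentation $P(\mathfrak M)$. Then each certificate is a first-order sentence, computable from $C$ and $M$. Indeed, there are finitely many combinatorial diagrams of given area and perimeter, and we quantify over their labels. Assertion 1 needs checking only for $|w|\le\tau$. Given assertion 1, an equality $w=1$ is expressed by $\operatorname{Area}(w)\le2C|w|$.

**Lemma 6.** *(a) A certified presentation is good, and every non-loxodromic element of its group is conjugate into $K'$.*

*(b) If $P(\mathfrak M)$ is good for every model $\mathfrak M$ of a theory $T$, then $T$ proves some certificate.*

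*Proof.* (a) Everything except malnormality is immediate from the choice of $b$. Suppose $1\ne\kappa\in K'$ and $x^{-1}\kappa x\in K'$, with $|x|>2M+2$. Let $x_1$ be the vertex at distance $M+2$ from $1$ on a geodesic to $x$. Every power of $\kappa$ moves $x_1$ by at most $b$. By assertion 3, some $x_1z$ with $|z|\le M$ conjugates $\kappa$ into $K'$. But $2\le|x_1z|\le2M+2$, contradicting assertion 4.

(b) Every model satisfies assertion 1 for some $C$. By compactness, finitely many values of $C$ suffice. By Lemma 5, all models then satisfy one linear isoperimetric inequality. Fix its constant $C$. Assertions 1, 2 and 4 hold in all models, for every $M$.

If assertion 3 failed in some model for every $M$, compactness would give a model violating (G2). So one certificate holds in all models, and the completeness theorem gives a proof of it. ∎

A loxodromic element $g$ is *WPD* if for every $\varepsilon$ there is $m$ such that only finitely many $h$ satisfy both $|h|\le\varepsilon$ and $|g^{-m}hg^m|\le\varepsilon$. We recall some facts about a torsion-free group $G$ with a hyperbolic Cayley graph.

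A loxodromic WPD element $g$ lies in a unique maximal cyclic subgroup, namely $E(g)=\{x:x^{-1}\langle g\rangle x\cap\langle g\rangle\ne1\}$ [DGO, §6.1]. Given finitely many pairwise non-commensurable such elements $g_j$, the subgroups $E(g_j)$ are hyperbolically embedded with respect to a generating set $X$ whose metric is bi-Lipschitz to the given one [AMS, §3]. This has two consequences.

- **(H1)** $G$ has a presentation on $X$ relative to the $E(g_j)$ with a linear relative isoperimetric inequality. Its relators have bounded length and involve only finitely many elements of the $E(g_j)$ [DGO, Theorem 4.24].
- **(H2)** Only finitely many elements of $E(g_j)$ have length below a given bound over $X\cup\bigcup_{l\ne j}E(g_l)$.

**Lemma 7.** *Let $P=\langle K,Z\mid\mathcal R\rangle$ be certified, and suppose all loxodromic elements of its group $G$ are WPD. Let $g$ be loxodromic with $E(g)=\langle g\rangle$. Then adjoining a letter $c$ and the relation $cgc^{-1}=a$ gives a good presentation.*

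*Proof.* By Lemma 6(a), $G$ is torsion-free. The new group $G'$ is an HNN extension of $G$, so $K$ embeds and (G4) holds.

*(G1).* Allow extra letters $g^j$, standing for $c^{-1}a^jc$, and do not count cells of $K$. The letters of $X$ and of $K\cup Z$ are words of bounded length in one another. Each relator in (H1) therefore has bounded area in the new presentation. So null words without $c$, in the enlarged alphabet, have linear area.

By Britton's lemma, any other null word contains either $cuc^{-1}$ with $u=g^j$ or $c^{-1}uc$ with $u=a^j$, where $u$ has no letter $c^{\pm1}$. Replace this subword by one letter. The cost is $O(|u|+1)$ and the length falls by $|u|+1$. This proves (G1). The same reductions show that the length of $h\in G$ over $K\cup Z\cup\langle g\rangle$ is at most its length in $G'$.

*(G2).* An element with bounded powers fixes a vertex of the Bass–Serre tree, so we may take it to be some $h\in G$. If $h$ is not conjugate into $K$ in $G$, then it is loxodromic in $G$. By (H2) and the previous paragraph, it is commensurable with $g$. So it is conjugate into $\langle g\rangle$, and hence into $K$ in $G'$.

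*(G3).* Suppose $1\ne\kappa\in K\cap xKx^{-1}$. Then $\kappa$ fixes the tree geodesic from $G$ to $xG$. Every edge of the tree has a $\langle g\rangle$-end and an $\langle a\rangle$-end. At the $\langle g\rangle$-end of a fixed edge, $\kappa$ is loxodromic in the vertex group. That vertex is therefore not an end of the geodesic, and the next edge has its $\langle g\rangle$-end there too. This contradicts malnormality of $\langle g\rangle$ in $G$. Hence $x\in G$, and so $x\in K$. ∎

## 5. Adding a forest of bags

We need a version of Greendlinger's lemma for trees, in the spirit of Gromov's graphical small cancellation theory and [DGO, §5]. Write $\|h\|$ for translation length.

**Lemma 8.** *Let a group act on a tree without inversions. Let $\mathcal H$ be a conjugation-invariant family of self-normalizing subgroups, generating $N$. Assume:*

- *every nontrivial element of a member of $\mathcal H$ has translation length greater than $180$;*
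- *axes of nontrivial elements of distinct members share at most $30$ edges.*

*Then for every vertex $x$ and every $1\ne g\in N$, the segment $[x,gx]$ contains a* **shell**: *a segment $\sigma$ of the axis of some $1\ne h\in H\in\mathcal H$ with $\|h\|-180\le|\sigma|\le\|h\|$.*

*Proof.* Write $g=h_1\cdots h_m$, with each $h_j$ in a member of $\mathcal H$ and $m$ minimal. Take a disc with $m$ holes and a base point $*$ on its outer boundary. Represent its fundamental group by sending the holes to the $h_j$.

Map the universal cover equivariantly to the tree. Send a lift of the outer boundary path monotonically onto $[x,gx]$, and send the boundary lines over the holes homeomorphically onto the corresponding axes. Each such line carries a member of $\mathcal H$, equivariantly. Make the map transverse to edge midpoints. Their preimages project to disjoint curves, of which we keep only the arcs with an end on a hole. Hole $j$ has $\|h_j\|$ arc ends.

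An arc from a hole to itself must enclose another hole, since boundary lines map injectively. Moreover, a lifted arc between holes joins lines carrying distinct members of $\mathcal H$. Otherwise the fundamental group of a neighbourhood of the arc and its holes would map into one member; for an arc from a hole to itself, this uses self-normalization. The outer boundary of that neighbourhood encloses at least two holes, and replacing them by one would reduce $m$.

Group the arcs into *bands* of parallel arcs, where parallelism may not cross $*$. By the preceding paragraph, a band between holes has at most $30$ arcs.

Suppose some hole has two bands to the outer boundary. Take a pair of arcs from two such bands at one hole $v_0$, cutting off an innermost region away from $*$. This region contains $m'\ge1$ other holes, each with at most one outer band. If no hole has two outer bands, use the whole disc and let $v_0$ be an extra isolated vertex.

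The holes in the region, together with $v_0$ and the bands between them, form a plane graph with $m'+1$ vertices. All its disc faces except possibly the outer one have at least three sides. By Euler's formula it has at most $3m'$ edges. So some hole other than $v_0$ meets at most six of these band ends. All but at most $180$ of its arcs lie in its single outer band, which gives the shell. ∎

**Proposition 9.** *Let $\langle K,Z\mid\mathcal R_0\rangle$ be good, with group $G_0$, and let $K\le K^*$. Let $S$ be a system with at most one special bag, such that $\mathcal G(S)$ is a forest. If that bag is an $R$-wheel, assume $R=1$ in $G_0$. If it is an arc, let $y(e)$ on its rim be any word over $K\cup Z$. Suppose*
$$L(S)\le K^*\quad\text{and}\quad L(S)\cap K=1.$$
*Then $\langle K^*,Z\mid\mathcal R_0,\ \text{labels of the tiles of }S\rangle$ is good. Its group $G^*$ contains $G_0$, and:*

*$(*)$ for every $\varepsilon$ there is $D$ such that, if $g\in G_0$ has length greater than $D$ in $G_0$, and $hg=gh'$ with $h,h'\in G^*$ of length at most $\varepsilon$, then $h\in G_0$.*

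*Proof.* **Step 1: gluing the bags.** Glue the bags along matched tiles to obtain a graph $\Theta$.

In a graph of girth $n$, a nonempty reduced path with both ends on a tile and no edges in that tile has length greater than $k$. It follows that gluing two such graphs along a tile preserves girth $n$. So $\Theta$ has girth $n$. A path that leaves a bag must return through the same tile, and hence:

$$\text{a nonempty reduced path between rim vertices, with no rim edges, has length}>k.\tag{2}$$

The tiles fill closed paths of $\Theta$ with linear area. This is clear inside one bag, since there are finitely many types of bag and each is simply connected once its tiles are filled. Otherwise, take a minimal subtree of bags containing a cyclically reduced path. The path makes an excursion of length $j>k$ into a leaf bag. Replace it by a path of length at most $k$ in the attaching tile. The cost is $O(j+k)=O(j-k)$, so induction on length applies.

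At any vertex of a bag, we may multiply all the outgoing $p(e)$ on the right by one element. This only conjugates labels of closed paths. Since $\mathcal G(S)$ is a forest, we can do this with products of the generators $\ell(\mu,v)^{\pm1}$ so that matched edges receive equal elements. We obtain elements $q(e)$ indexed by the oriented edges of $\Theta$, and from now on we use $\lambda(e)=q(e)^{-1}y(e)q(\bar e)$.

Apart from the equality for two rim edges leaving one vertex, the $q(e)$ are a free basis of a subgroup. To see this, map $L(S)$ to the corresponding free group by killing every $\ell(\mu,v)$. This subgroup meets $K$ trivially.

**Step 2: axes.** Let $\Gamma=G_0*_KK^*$ act on its Bass–Serre tree $\mathcal T$. Call cosets of $K^*$ *black* and cosets of $G_0$ *white*. The neighbours of a white vertex $v$ form a copy of $G_0/K$. Give them the metric $d_v$, where the distance from $xK$ to $x'K$ is the least number of $Z$-letters in a word for $x^{-1}x'$ in $G_0$. The *angle* of a path $u,v,u'$ is $d_v(u,u')$.

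Choose a base vertex in each component of $\Theta$. The labels of closed paths at that vertex form a subgroup of $\Gamma$. Let $\mathcal H$ consist of all conjugates of these subgroups, and let $N=\langle\mathcal H\rangle$. Then $G^*=\Gamma/N$.

Represent $1\ne h\in H\in\mathcal H$, up to conjugacy, by a cyclically reduced path $\pi$ with no closed subpath in the rim. This is possible because such subpaths have trivial label in $\Gamma$. Call the maximal rim subpaths of $\pi$ *passages*.

Each non-rim edge contributes a syllable $y(e)\in G_0\setminus K$. Consecutive non-rim edges $e,f$ contribute the syllable $q(\bar e)q(f)^{-1}\in K^*\setminus K$. A passage between non-rim edges $e$ and $f$ contributes
$$y(e)\,\kappa\,o\,\kappa'\,y(f),\qquad\kappa,\kappa'\in K^*\setminus K,\quad o\in G_0.$$
If $o\in K$, merge the middle three syllables. If their product lies in $K$, merge all five. If that product also lies in $K$, then (G4) and (G3) force $y(f)=y(e)^{-1}$ and $\kappa o\kappa'=1$. In this last case the two neighbouring syllables merge to
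$$q(\bar e_-)\,q(e)^{-1}q(\bar f)\,q(f_+)^{-1},$$
where $e_-$ precedes $e$ and $f_+$ follows $f$. The passage has distinct ends, so $e\ne\bar f$. This word is therefore freely reduced and does not lie in $K$, and the reduction stops. By (2), reductions at different passages do not interfere.

So if $\pi$ has $j$ non-rim edges, then
$$\|h\|\ge2(j-2j/k)\ge j>5000.$$
In particular $|\pi|=O(\|h\|)$. All angles on the axis of $h$ are bounded by a constant $r_0$ independent of $h$, and every black vertex on the axis comes from a vertex of $\pi$.

Call a black vertex of the axis *regular* if the segment of length $4$ centred there is the image of two consecutive non-rim edges. The other black vertices occur in runs of at most four, separated by at least $k-2$ regular ones.

**Step 3: small cancellation.** Let $H_1,H_2$ be the subgroups of two components of $\Theta$, possibly the same. Suppose axes from $\gamma_1H_1\gamma_1^{-1}$ and $\gamma_2H_2\gamma_2^{-1}$ share more than $30$ edges. Then some common segment of length $4$ is regular for both. Say it comes from edges $e,f$ and from edges $e',f'$.

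The two tree edges coming from $e$ are $gK$ and $gy(e)K$, where $g=\gamma_1\lambda(\pi_1)q(e)^{-1}$ and $\pi_1$ runs from the base vertex to the start of $e$. Define $g'$ and $\pi_2$ similarly for $e'$. From $gK=g'K$ and $gy(e)K=g'y(e')K$, conditions (G4) and (G3) give $y(e)=y(e')$ and $g=g'$.

The same argument for $f,f'$ then gives $q(\bar e)q(f)^{-1}=q(\bar e')q(f')^{-1}$, so $e=e'$. Hence the components coincide, and $\gamma_1^{-1}\gamma_2=\lambda(\pi_1\pi_2^{-1})\in H_1$.

This proves both the overlap bound and self-normalization, so Lemma 8 applies. In particular, every nontrivial element of $N$ moves every vertex by more than $4800$. Thus $K^*$ and $G_0$ embed in $G^*$. Also, (G4) holds in $\Gamma$ by normal forms, and therefore in $G^*$.

**Step 4: (G1).** Write a null word as $\kappa_0w_1\kappa_1\cdots w_s\kappa_s$, with $\kappa_i\in K^*$ and $w_i$ words over $K\cup Z$. Give it complexity $\Phi=\sum|w_i|+Ms$, where $M=2r_0+2$.

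If some $w_i$ or some inner $\kappa_i$ represents an element of $K$, merge syllables. By (G1) for $G_0$, the cost is bounded by a constant times the drop in $\Phi$. These moves alone give a linear isoperimetric inequality for $\Gamma$.

If no such move applies and $s>0$, the word traces a geodesic of $\mathcal T$ containing a shell, for some $h$. Trim the shell to have black ends. It corresponds to a subword $v=w_i\kappa_i\cdots w_j$ with more than $2400$ syllables from $G_0$.

Completing one period along the axis gives a word $v'$ with at most $91$ such syllables, each of length at most $M$. In $\Gamma$ we have $vv'=\kappa\lambda(\pi)\kappa^{-1}$, where $\kappa\in K^*$ and $\pi$ is a closed path of length $O(|v|)$. By Step 1 and the inequality for $\Gamma$, replacing $v$ by $v'^{-1}$ costs $O(|v|)$. It lowers $\Phi$ by at least $|v|$. This proves (G1).

**Step 5: (G3).** Let $\bar d$ denote distance in $\mathcal T/N$. The ends of a shell are at $\bar d$-distance at most $180$.

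Suppose $1\ne\kappa\in K^*$ fixes a second black vertex of $\mathcal T/N$. Let $x\in\mathcal T$ be the vertex $K^*$, and let $x'$ be a nearest lift of the second vertex. Since $K$ is malnormal in $G_0$, the segments $[x,x']$ and $[x,\kappa x']$ share at most one edge. Let $z$ be their branch point.

The vertices $x'\ne\kappa x'$ lie in one $N$-orbit, so $[x',\kappa x']$ contains a shell, for some $h\in H$. Both $[z,x']$ and $[z,\kappa x']$ project to geodesics. So the shell crosses $z$, and the lengths of its two parts differ by at most $180$. Both parts are therefore longer than $30$, and the axes of $h$ and $\kappa h\kappa^{-1}$ share more than $30$ edges. Step 3 gives $\kappa\in H\le N$, a contradiction.

**Step 6: angles.** Consider a closed path of length $l$ in $\mathcal T/N$. Replacing a shell by its complement shortens the path by at least $\|h\|-360\ge\|h\|/2$. So, as a $1$-cycle, the path is a sum of projected periods of axes of total length at most $2l$.

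Fix one visit $u_0,v,u_1$ of the path to a white vertex $v$. Consider the $1$-cochain with value $d_v(u_0,u)$ on the edge from $v$ to $u$, and zero on edges not meeting $v$. Evaluating it on our cycle gives
$$d_v(u_0,u_1)\le2r_0l+(\text{sum of the angles at the other visits to }v).\tag{3}$$

A word traces a path with one white vertex, of angle at most $1$, for each $Z$-letter. An element $g\in G_0$ can instead be traced through a single white vertex. So (3) shows that $G_0$ is undistorted in $G^*$.

For $(*)$, trace $hgh'^{-1}g^{-1}$ in this way. If $h\notin G_0$, the two occurrences of $g$ pass through distinct white vertices. Then (3) bounds the length of $g$ in terms of $\varepsilon$.

**Step 7: (G2).** Given an element of $G^*$ with bounded powers, choose a lift $g\in\Gamma$ of least translation length. If $g$ is elliptic, it is conjugate into $K^*$ or $G_0$, and we finish by Step 6 and (G2) for $G_0$. So suppose $g$ is hyperbolic. In particular, $g\notin N$.

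Let $\sigma$ be a common segment of the axes of $g$ and of some $1\ne h\in H\in\mathcal H$. Then $|\sigma|\le\|g\|+30$, since otherwise Step 3, applied to $h$ and $ghg^{-1}$, gives $g\in H$. It follows that
$$|\sigma|\le\|h\|/2+30.\tag{4}$$
Indeed, otherwise more than half a period of $h$ lies within one period of $g$, and one of $h^{\pm1}g$ has smaller translation length than $g$.

We claim that $d(u,v)\le2\bar d(u,v)$ for vertices $u,v$ on the axis of $g$. This contradicts boundedness. Use induction on $\bar d(u,v)$.

Choose $u'\in Nu$ nearest to $v$. We may assume $u'\ne u$. Let $z$ be the median of $u,u',v$, and let $[x,x']\subset[u,u']$ be a shell, for some $h$. By (4) and the choice of $u'$, the shell crosses $z$, with $x\in[u,z]$, and
$$d(x,z)\le\|h\|/2+30,\qquad d(z,x')\ge\|h\|/2-210.$$
Therefore
$$\bar d(u,x)\le\bar d(u,v)-d(z,v)-(\|h\|/2-390).$$
Since $\|h\|/2+30\le2(\|h\|/2-390)$, the inductive hypothesis for $u,x$ proves the claim. ∎

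## 6. The self-referential construction

We now describe a program $\Pi$. By Kleene's recursion theorem, it may use its own code. So it can compute in $K$, in the system $S_\Pi=S(r,i_0,\Pi)$, and in the subgroup $L_\Pi=L(r,i_0,\Pi)\le U$. The constant $i_0$ is chosen in Lemma 11, independently of $\Pi$. Note that $K$ does not depend on $\Pi$ or $i_0$.

### States and theories

A *state* $s$ records:

- a finite alphabet $Z\ni t$ and finitely many relations of the form $cgc^{-1}=a$;
- the instructions printed so far and their printing times, which $\Pi$ can recover by simulating itself;
- a rim label, which is a word over $K\cup Z$, for each arc printed so far.

The initial state has $Z=\{t\}$ and nothing else.

Let $P_s$ be the presentation over $K$ and $Z$ whose relators are the recorded relations, the labels of the recorded arcs, and the labels of all inputs and outputs of $S_\Pi$. Let $S_s$ be the system obtained from the recorded instructions, with all other instructions blank. Both are computable from $s$.

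Call $s$ **final** if $\Pi$ never prints anything beyond the instructions recorded in $s$. In that case $S_s=S_\Pi$. Call $s$ **sound** if the following implication holds:

> If $s$ is final, then $P_s$ is certified.

In the end no state will be final. We use soundness to prove, by contradiction, that the program never gets stuck.

We define a theory $T(s)$, and a theory $T(s,\beta)$ for each proposed new special bag $\beta$, given with its rim label. The language has a group sort with constants for $K$, and a sort of oriented edges with constants for the edges of $S_s$. It has a function $p$ from edges to the group and a relation for matches. For each allowed type of bag, it has a relation holding of the tuples that list the edges of a bag of that type.

The allowed types are the seeds, the replicator, and a separate type for each recorded special bag and for $\beta$. There are finitely many of them. The axioms are as follows.

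- **(T1)** The group axioms, and all equalities and inequalities of $K$.
- **(T2)** The edges form a system with exactly one bag of each special type, and $p$ induces a homomorphism from its group $L$.
- **(T3)** For each $j$: any word of length $j$ in the $p(e)^{\pm1}$ with value $1$ bounds a diagram over (1) with at most $42j$ triangles.
- **(T4)** For each $j$ and each $\kappa\in K\setminus L_\Pi$: no word of length $j$ in the $p(e)^{\pm1}$ has value $\kappa$.
- **(T5)** Named edges are distinct. Each bag of $S_s$ is a bag of the stated type, with exactly the matches it has in $S_s$. The value of $p$ on the $j$-th edge of $S_s$, in order of creation, is the element of $K$ attached to the $j$-th edge of $S_\Pi$.
- **(T6)** For each $i\ge i_0$: every cycle of length at most $i$ in the graph of bags lies in the set $\mathcal B_i$ of $S_s$.

These theories are recursively enumerable, uniformly in $s$ and $\beta$. A structure $\mathfrak M$ defines a presentation $P(\mathfrak M)$ over its group sort, whose relators are the recorded relations and the labels of all its tiles.

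If $s$ is final, the actual structure $(K,S_\Pi,p)$ is a model of $T(s)$, by Lemmas 2 and 3. Its presentation is $P_s$.

**Lemma 10.** *Suppose $s$ is final and $P_s$ is good.*

*(a) $T(s)$ proves a certificate. So does $T(s,\beta)$, if $\beta$ is an arc, or an $R$-wheel with $R=1$ in $P_s$.*

*(b) Every loxodromic element of the group $G_0$ of $P_s$ is WPD.*

*Proof.* (a) Take any model, with group $K^*\ge K$. By (T5), its system is a disjoint union of $S_s$ and another system $S$, with no matches between them. By (T6), $\mathcal G(S)$ is a forest. By (T2), the only possible special bag of $S$ is $\beta$.

By (T3), $L(S_s)*L(S)$ embeds in $K^*$. The first factor is $L_\Pi$, because $s$ is final. With (T4), this gives $L(S)\cap K=1$. So Proposition 9 shows that the presentation of the model is good. Now apply Lemma 6(b).

(b) Take a nonprincipal ultrapower of the actual structure, indexed by $\mathbb N$. As in (a), Proposition 9 applies to it. Given a loxodromic $g$ and $\varepsilon$, choose $m$ such that $|g^m|$ exceeds the constant in $(*)$.

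Suppose infinitely many distinct $h_j\in G_0$ satisfy $h_jg^m=g^mh_j'$, with $|h_j|,|h_j'|\le\varepsilon$. These equalities have uniformly bounded area. So the ultralimit words satisfy $hg^m=g^mh'$ in $G^*$, and $(*)$ gives $h\in G_0$. A finite diagram then equates $h$ with a fixed word over $K\cup Z$. By Łoś's theorem, infinitely many $h_j$ equal that word, a contradiction. ∎

**Lemma 11.** *There is $i_0$ for which the initial state is sound, whatever $\Pi$ is.*

*Proof.* Consider the theory above with no special types, no named edges and no recorded relations. Let (T4) range over all $\kappa\ne1$, and let (T6) forbid all cycles. Proposition 9, with $G_0=K*\langle t\rangle$, shows that all its models have good presentations. So finitely many of its axioms prove a certificate.

These axioms forbid only cycles up to some length, and only finitely many values $\kappa\neq1$. Each such $\kappa$ lies in at most one of the free factors $L(r,i_0,\Pi)$ of $J$. So for large $i_0$, the axioms hold in the actual structure of every program that prints nothing. ∎

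### Moves

The program changes its state by three moves.

**Conjugate$(w)$.** Search simultaneously for either of the following.

- A derivation in $P_s$ that $w$ is conjugate into $K$. In this case keep the state.
- A word $g$, a derivation in $P_s$ that $w$ is a power of $g$, and a proof of a certificate from $T(s')$. Here $s'$ is obtained from $s$ by adding a new letter $c$ and the relation $cgc^{-1}=a$. In this case pass to $s'$.

**Arc$(w)$ and Wheel$(R)$.** Let $\beta$ be the arc with rim label $w$, or the $R$-wheel. The second move is made only when $R=1$ has been derived in $P_s$. Search for a proof of a certificate from $T(s,\beta)$. On finding one, choose $i>i_0$ so that every bag named in the proof lies in $\mathcal B_{i-1}$, and every instance of (T6) used has index less than $i$. Idle for $i$ steps. Then print the instruction for $\beta$ and record it in the state.

**Lemma 12.** *A move begun in a sound state terminates in a sound state.*

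*Proof.* Suppose the search runs forever. Then nothing more is printed, so $s$ is final and $P_s$ is certified.

For Arc and Wheel, Lemma 10(a) says that the desired proof exists, a contradiction.

For Conjugate, $w$ is not conjugate into $K$, so it is loxodromic by Lemma 6(a). By Lemma 10(b) it is WPD. Let $g$ generate $E(w)$. By Lemma 7, $P_{s'}$ is good. The state $s'$ records the same instructions as $s$, so it is also final. Lemma 10(a) supplies the desired proof, again a contradiction.

So the move terminates. Suppose its resulting state is final. If the state is unchanged, there is nothing to prove. Otherwise, after Conjugate, the actual structure is a model of $T(s')$ and satisfies the certificate that was found.

After Arc or Wheel, the special bags of $S_\Pi$ are exactly the previously recorded ones and $\beta$. Moreover, $S_\Pi$ agrees with $S_s$ before phase $i$. By Lemmas 2 and 3, the actual structure satisfies every axiom used in the proof. So it again satisfies the certificate. ∎

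### The program

Name the new letters $c_1,c_2,\dots$ in order of introduction. List all words $w_1,w_2,\dots$ over $K\cup\{t,c_1,c_2,\dots\}$, each infinitely often. Also list all possible finite derivations of equalities, with their relators identified explicitly, so that validity in $P_s$ is decidable.

In round $j$, the program inspects those of the first $j$ derivations that are valid in the current $P_s$, and does the following.

1. If one of them shows $a=1$, halt.
2. For each one showing $x^{-1}\kappa x=\kappa'$, with $\kappa,\kappa'\in K\setminus\{1\}$, search for a derivation that $x$ equals an element of $K$.
3. For each one showing $R=1$, with $R$ a word over $Y^{\pm1}$ of length at least $n$, perform Wheel$(R)$.
4. If $w_j$ uses only letters already introduced, perform Conjugate$(w_j)$ and then Arc$(w_j)$.

By Lemmas 11 and 12, every state reached is sound and every move terminates.

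The program cannot halt in step 1. If it did, its state would be final, so $P_s$ would be certified and $K$ would embed. Similarly, it cannot search forever in step 2, because $K$ is malnormal in a certified presentation. Hence **every round is completed**.

## 7. Proofs of the main results

*Proof of Theorem A.* Let $G$ be the group given by the union of the increasing presentations $P_s$. Every equality in $G$ has a finite derivation, which is eventually inspected.

*$K$ embeds in $G$.* The program never halts, so $a\ne1$ in $G$. Every nontrivial element of $K$ is conjugate to $a$, so $K$ embeds. In particular, $G$ is infinite and contains $A$.

*$G$ has two conjugacy classes.* The Conjugate moves make every element of $G$ conjugate into $K$. So every nontrivial element is conjugate to $a$, and $G$ is torsion-free.

*$G$ is finitely presented.* The relation added by Arc$(w)$ expresses $w$ in terms of $Y$ and $L_\Pi\le U$. Hence $G=\langle U,t\rangle=\langle Y\rangle$. Put
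$$\widetilde G=(U*\langle t\rangle)\big/\langle\!\langle\text{labels of the seeds of }S_\Pi\rangle\!\rangle.$$
This group is finitely presented, is generated by $Y$, and maps onto $G$.

Let $R$ be a word over $Y^{\pm1}$ that is trivial in $G$. Pad it with cancelling pairs to have length at least $n$. By step 3, $S_\Pi$ contains an $R$-wheel. By Lemma 2(c), $R$ is trivial in $\widetilde G$. Therefore $\widetilde G\cong G$.

*$G$ has solvable power problem.* It is finitely presented and simple, so its word problem is solvable. By step 2, $K$ is malnormal in $G$. Given $g\ne1$ and $h$, find by search a conjugator taking $g$ to $a$, and apply it to $h$. If the result does not commute with $a$, then $h\notin\langle g\rangle$. Otherwise the result lies in $K$. Find it there by enumerating derivations, and use the algorithm for $K$. ∎

*Proof of Corollary B.* Apply Theorem A with $A$ free of rank two.

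(1) The group $G$ contains $A$, so it has exponential growth. Its conjugacy growth function is at most $2$.

(2) Every nontrivial element of a free group, viewed as a word map, takes a nontrivial value in $A$. Its set of values in $G$ contains $1$ and is invariant under conjugation, so it is all of $G$.

(3) Since $G$ is torsion-free, its nontrivial virtually cyclic subgroups are infinite cyclic. They are all conjugate to $\langle a\rangle$.

(4) Take unary function symbols for the generators of $G$ and their inverses. Finitely many axioms say that these define a $G$-action, and one more says that $a$ has no fixed point. All nontrivial elements are conjugate to $a$, so the models are exactly the nonempty free $G$-sets. They are infinite, and any two of the same uncountable cardinality are isomorphic, so the theory is complete.

The theory of free $G$-sets eliminates quantifiers, and an atomic formula in one variable, with parameters, defines the empty set, one point, or everything. So the theory is strongly minimal. ∎
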